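\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\add}{add}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\FT}{\mathbf{FT}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}

\title{Categorical diagonalization of the full twist in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

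\begin{document}

\begin{abstract}
We prove that the Rouquier complex of the full twist on $n$ strands is categorically diagonalizable over the integers, and hence over every commutative ring. This settles in type $A$, for all primes $p$, the diagonalization conjecture of Elias and Jensen for $p$-cells. The eigenmaps are integral lifts of the determinants attached to Young diagrams, and we show that they are invertible on their cells by evaluating them on grids of points in the plane. As a consequence, we obtain categorified Young idempotents with integer coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The Young idempotents of the Hecke algebra are the spectral projectors of the full twists. Elias and Hogancamp lifted this statement to complexes of Soergel bimodules in characteristic zero \cite{EH2,EH3}. In their theory each eigenvalue comes with a chain map from a shift of the identity to the full twist, called an eigenmap, and the main difficulty is to produce these maps. Their argument draws on the Hodge theory of Soergel bimodules \cite{EW2}.

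That theory fails in characteristic $p$. The indecomposable bimodules then give the $p$-canonical basis, which in type $A$ differs from the Kazhdan--Lusztig basis for primes that grow exponentially with the rank \cite{Wi}. Elias and Jensen \cite{EJ} conjectured that the full twist is diagonalizable all the same, with $p$-cells in the role of Kazhdan--Lusztig cells, and they proved this in type $C_2$. In this paper we prove it for all symmetric groups and all primes.

\subsection{}
Let $\CS(k)$ be the category of Soergel bimodules for $S_n$ over a commutative ring $k$. We write $R$ for its unit object and $\FT\in K^b(\CS(k))$ for the full twist. A partition $\lambda$ of $n$ determines a Young subgroup $S_\lambda$, and the longest element of $S_\lambda$ determines a bimodule $B_\lambda$. Consider the two-sided tensor ideals:
$$
\CI_\lambda=\langle B_\lambda\rangle,\qquad \CI_{\rhd\lambda}=\langle B_\nu\ :\ \nu\rhd\lambda\rangle
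$$
where $\rhd$ is the strict dominance order. Over a field, the subquotients formed from these ideals are the two-sided $p$-cells \cite{Je}. Define the grading shift:
$$
\Sigma_\lambda=\big(2c(\lambda)-2c(\lambda^t)\big)\,[-2c(\lambda)],\qquad c(\lambda)=\sum_j (j-1)\lambda_j
$$
where round brackets refer to the internal degree and square brackets to the homological degree.

\begin{definition}[\cite{EH3}]
A chain map $\alpha:\Sigma_\lambda R\to\FT$ is a \textbf{$\lambda$-equivalence} if, for every $M\in\CI_\lambda$, the maps $\alpha\otimes M$ and $M\otimes\alpha$ are homotopy equivalences over the quotient category $\CS(k)/\CI_{\rhd\lambda}$.
\end{definition}

In type $A$, the diagonalization conjecture takes the following form.

\begin{conjecture}[\cite{EJ}]\label{conj}
Over a field of characteristic $p$ there is a $\lambda$-equivalence for every $\lambda$, and these maps diagonalize $\FT$.
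\end{conjecture}

\subsection{}
Our main results are integral statements which contain Conjecture \ref{conj}.

\begin{theorem}\label{thm:eigenmaps}
For every partition $\lambda$ of $n$ there is a chain map $\alpha_\lambda:\Sigma_\lambda R\to\FT$, defined over $\ZZ$, which is a $\lambda$-equivalence over every commutative ring $k$.
\end{theorem}

\begin{theorem}\label{thm:projectors}
There are complexes $P_\lambda\in K^-(\CS(\ZZ))$ such that, over every commutative ring:
\begin{itemize}
\item[(a)] $R$ is an iterated cone of the $P_\lambda$, each used once. Moreover, $P_\lambda\otimes P_\lambda\simeq P_\lambda$ and $P_\lambda\otimes P_\mu\simeq0$ for $\lambda\ne\mu$.
\item[(b)] $\Cone(\alpha_\lambda)\otimes P_\lambda\simeq 0\simeq P_\lambda\otimes\Cone(\alpha_\lambda)$.
\item[(c)] $\bigotimes_{\lambda}\Cone(\alpha_\lambda)\simeq0$, with the factors in any order.
\end{itemize}
\end{theorem}

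One can treat the full twists $\FT_m$ on the first $m$ strands simultaneously. For a standard Young tableau $T$, let $T_m$ be the shape formed by its entries $1,\ldots,m$.

\begin{corollary}\label{cor:tableaux}
Over every commutative ring, $R$ is an iterated cone of the orthogonal idempotents $P_T=P_{T_1}\otimes\cdots\otimes P_{T_n}$, where $T$ runs over the standard Young tableaux of size $n$. For all $m$, the map $\alpha_{T_m}$ induces an equivalence $\Sigma_{T_m}P_T\simeq\FT_m\otimes P_T$.
\end{corollary}

\subsection{}
Gorsky, Negu\c{t} and Rasmussen \cite{GNR} match the full twist with the determinant of the tautological bundle on the flag Hilbert scheme, and its eigenmaps with sections of that line bundle. The sections that we need are the polynomials:
\begin{equation}\label{eq:Delta}
\Delta_\lambda=\det\big(x_i^{\,r}y_i^{\,s}\big)\in\ZZ[x_1,\ldots,x_n,y_1,\ldots,y_n]
\end{equation}
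Here the rows are indexed by $i$, and the columns by the pairs $(r,s)$ with $0\le r<\lambda_{s+1}$. Over $\QQ$, the deformed link homology of Gorsky and Hogancamp \cite{GH} turns $\Delta_\lambda$ into a chain map. We show that this map is defined over $\ZZ$.

As in \cite{EH3}, we then test the map on the single bimodule $B_\lambda$, where it acts by a scalar. The heart of the proof is that this scalar is prime to $p$. We construct a functor which kills $\CI_{\rhd\lambda}$, and which evaluates $\Delta_\lambda$ on a grid of shape $\lambda$ in the plane over $\overline{\FF}_p$. Such grids are familiar from the work of Garsia and Haiman \cite{GaHa}. On them $\Delta_\lambda$ is a product of Vandermonde determinants, so it is nonzero in every characteristic.

In characteristic zero, the results above are due to \cite{EH3}, and we quote from there the value of the shift $\Sigma_\lambda$. We do not treat other Weyl groups, or the companion conjecture of \cite{EJ} on the half twist.

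\subsection{}
The paper is organized as follows:
\begin{itemize}
\item In Section \ref{sec:cells}, we construct the evaluation functors and compute the action of $\FT$ on $B_\lambda$.
\item In Section \ref{sec:eigenmaps}, we construct the eigenmaps and prove Theorem \ref{thm:eigenmaps}.
\item In Section \ref{sec:idempotents}, we prove Theorem \ref{thm:projectors} and Corollary \ref{cor:tableaux}.
\item In Section \ref{sec:appendix}, we prove two lemmas of homological algebra.
\end{itemize}

\section{The Soergel category and its cells}\label{sec:cells}

\subsection{Soergel bimodules}
Let $R=\ZZ[x_1,\ldots,x_n]$ with $\deg x_i=2$, and write $M(1)^j=M^{j+1}$. The Bott--Samelson bimodules are the tensor products of the bimodules $B_i=R\otimes_{R^{s_i}}R(1)$. We write $\Hom$ for the space of bimodule maps of all degrees. Between Bott--Samelson bimodules it is a finitely generated free $R$-module, and the resulting category is the diagrammatic Hecke category \cite{EKh,EW1,Abe}.

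To obtain $\CS(k)$, we extend scalars to $k$ in the morphism spaces and then adjoin shifts, direct sums and direct summands. If $k$ is flat over $\ZZ$, its objects are bimodules over $k[x_1,\ldots,x_n]$, and we denote this ring by $R$ as well. A tensor ideal is always closed under shifts, sums and summands. The quotient by a tensor ideal $\CI$ kills the morphisms which factor through objects of $\CI$.

The partition $\lambda$ cuts $\{1,\ldots,n\}$ into consecutive \textbf{blocks} of sizes $\lambda_1,\lambda_2,\ldots$. If $w_\lambda$ is the longest element of $S_\lambda$, then:
$$
B_\lambda=R\otimes_{R^{S_\lambda}}R\,(\ell(w_\lambda))
$$
This bimodule is self-adjoint, and its endomorphisms of degree $0$ are scalars. For $s_i\in S_\lambda$, both $B_i\otimes B_\lambda$ and $B_\lambda\otimes B_i$ are isomorphic to $B_\lambda(1)\oplus B_\lambda(-1)$. Since $R^{S_\lambda}\subset R$ is a Frobenius extension, $\Hom(R,B_\lambda)$ is free of rank one. It has a generator $\eta$ whose composite with the multiplication map $B_\lambda\to R$ is:
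$$
V_\lambda=\prod_{i<j\text{ in the same block}}(x_i-x_j)
$$

Define $d:B_i\to R$ and $h:R\to B_i$ by $d(f\otimes g)=fg$ and $h(1)=x_i\otimes1-1\otimes x_{i+1}$. The Rouquier complexes are:
$$
F_i=\big[B_i\xrightarrow{\ d\ }R(1)\big],\qquad F_i^{-1}=\big[R(-1)\xrightarrow{\ h\ }B_i\big]
$$
with $B_i$ in homological degree $0$. They are mutually inverse and satisfy the braid relations over $\ZZ$ \cite{Ro,EKr}. Omitting tensor signs, we represent the full twist by the word:
\begin{equation}\label{eq:FT}
\FT=L_2L_3\cdots L_n,\qquad L_m=F_{m-1}\cdots F_1F_1\cdots F_{m-1}
\end{equation}

\begin{lemma}\label{lem:commute}
We have $\FT\otimes B_i\simeq B_i\otimes\FT$.
\end{lemma}

\begin{proof}
The homotopy classes of degree $0$ maps $R(1)[-1]\to F_i$ form a free abelian group of rank one, and the cone of a generator is $B_i$. Conjugation by $\FT$ is a triangulated autoequivalence which fixes $R$ and $F_i$ up to isomorphism. Hence it fixes $B_i$.
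\end{proof}

\subsection{Cells}\label{sub:cells}
Fix a prime $p$. For $w\in S_n$, let $\nu(w)$ be the transpose of its Robinson--Schensted shape, so that $\nu(w_\lambda)=\lambda$. We will use the following known facts.

\begin{itemize}
\item[(C1)] \cite{EW1,JW} The category $\CS(\ZZ_p)$ is Krull--Schmidt. Up to shift, its indecomposable objects are the $B_w$ for $w\in S_n$, and their classes form the $p$-canonical basis. We have $B_{w_\lambda}=B_\lambda$. If a shift of $B_w$ is a summand of $B_i\otimes M$ (respectively $M\otimes B_i$), then $s_i$ is a left (respectively right) descent of $w$.
\item[(C2)] \cite{Je} The two-sided $p$-cells of $S_n$ are the fibers of $w\mapsto\nu(w)$. In particular, $B_w\in\CI_{\nu(w)}$.
\item[(C3)] \cite{EH3} Over a field of characteristic zero, $\FT\otimes B_\lambda\simeq\Sigma_\lambda B_\lambda$ modulo $\CI_{\rhd\lambda}$.
\end{itemize}

We also need a property of the Robinson--Schensted correspondence:
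\begin{equation}\label{eq:RS}
\text{if every $s_i\in S_\lambda$ is a left and right descent of $w$, then $w=w_\lambda$ or $\nu(w)\rhd\lambda$.}
\end{equation}
Indeed, the transposes of the two tableaux of such a $w$ are standardizations of semistandard tableaux of shape $\nu(w)$ and weight $\lambda$. The Kostka number $K_{\nu\lambda}$ vanishes unless $\nu\unrhd\lambda$, and $K_{\lambda\lambda}=1$.

\subsection{The evaluation functor}\label{sub:Gamma}
We continue to work over $\ZZ_p$. Let $\FF=\overline{\FF}_p$, and choose distinct elements $a_1,\ldots,a_n\in\FF$. Let $\xi\in\FF^n$ be the point whose coordinates in the $j$-th block of $\lambda$ are $a_1,\ldots,a_{\lambda_j}$.

\begin{lemma}\label{lem:vanish}
If $M\in\CI_{\rhd\lambda}$, then every composite $R\to M\to R$ is multiplication by a polynomial which vanishes at $\xi$.
\end{lemma}

\begin{proof}
For $w\in S_n$, let $R_w$ denote $R$ with the right action twisted so that $1\cdot r=w(r)$. Every endomorphism of $R_w$ is left multiplication by a polynomial. Call a bimodule $M$ \emph{negligible} if, for all $w$, every composite $R_w\xrightarrow{f}M\xrightarrow{g}R_w$ vanishes on the orbit $S_n\xi$. This property passes to sums and summands.

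We first claim that if $\tau=(i\,j)$ is a transposition and $M=R\otimes_{R^\tau}N$, then $gf$ is divisible by $x_i-x_j$. Since $1,x_i$ is a basis of $R$ over $R^\tau$, we may write $f(1)=x_i\otimes m+1\otimes m'$. Put $\tilde x=w^{-1}(x_i)$, so that $x_if(1)=f(1)\tilde x$. Comparing the coefficients of $x_i$ gives $m'=m\tilde x-(x_i+x_j)m$. With $\gamma=g(1\otimes m)$, we obtain:
$$
gf(1)=x_i\gamma+x_i\gamma-(x_i+x_j)\gamma=(x_i-x_j)\gamma
$$
which proves the claim.

Now let $\nu\rhd\lambda$. The value $a_r$ occurs $\lambda^t_r$ times among the coordinates of $\xi$. If some point of $S_n\xi$ had distinct coordinates within each block of $\nu$, then for all $l$ we would have:
$$
\nu_1+\cdots+\nu_l\le\sum_r\min(l,\lambda_r^t)=\lambda_1+\cdots+\lambda_l
$$
which is false. So every point of $S_n\xi$ is fixed by some transposition $\tau\in S_\nu$. For each such $\tau$, a bimodule $B_\nu\otimes M''$ has the form $R\otimes_{R^\tau}N$. By the claim, $B_\nu\otimes M''$ is negligible.

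It remains to show that $B_i\otimes M$ is negligible whenever $M$ is. Let $gf$ factor through $B_i\otimes M$, and let $\zeta\in S_n\xi$. If $\zeta_i=\zeta_{i+1}$, then $gf$ vanishes at $\zeta$ by the claim. Otherwise, use the following identity of endomorphisms of $B_i$:
$$
(x_i-x_{i+1})\otimes1=(x_i\otimes1-1\otimes x_{i+1})-(x_{i+1}\otimes1-1\otimes x_{i+1})
$$
The first term on the right factors through $R$, and the second factors through $R_{s_i}$. Hence $(x_i-x_{i+1})gf$ is the difference of a composite through $M$ and a composite through $R_{s_i}\otimes M$. The latter is obtained by applying $s_i$ to a composite $R_{s_iw}\to M\to R_{s_iw}$. Both vanish on $S_n\xi$, so $gf$ vanishes at $\zeta$.
\end{proof}

\begin{definition}
For $M\in\CS(\ZZ_p)$, define:
$$
\Gamma(M)=\frac{\Hom(R,M)\otimes_{\ZZ_p}\FF}{\{f\ :\ (gf)(\xi)=0\text{ for all }g\in\Hom(M,R)\}}
$$
\end{definition}

This is an additive functor to ungraded $\FF$-vector spaces. Polynomials act on $\Gamma(M)$, from the left or from the right, by their values at $\xi$. By Lemma \ref{lem:vanish}, the functor factors through $\CS(\ZZ_p)/\CI_{\rhd\lambda}$. Since $V_\lambda(\xi)\ne0$, we have:
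\begin{equation}\label{eq:GammaB}
\Gamma(B_\lambda)=\FF\cdot\eta\neq0
\end{equation}

\subsection{The full twist on a cell}

\begin{proposition}\label{prop:shift}
Over $\ZZ_p$, both $\FT\otimes B_\lambda$ and $B_\lambda\otimes\FT$ are homotopy equivalent to $\Sigma_\lambda B_\lambda$ modulo $\CI_{\rhd\lambda}$.
\end{proposition}

\begin{proof}
Exchanging left and right preserves $\FT$, $B_\lambda$ and $\CI_{\rhd\lambda}$, so it is enough to treat $\FT\otimes B_\lambda$. Let $D$ be its minimal complex. For $s_i\in S_\lambda$, Lemma \ref{lem:commute} gives:
$$
B_i\otimes D\simeq D(1)\oplus D(-1)\simeq D\otimes B_i
$$
A minimal complex is a termwise summand of any complex equivalent to it. By (C1), every $B_w$ which occurs in $D$ therefore has $s_i$ as a left and right descent. By \eqref{eq:RS} and (C2), it is either $B_\lambda$ or an object of $\CI_{\rhd\lambda}$.

So the image $\overline D$ of $D$ in the quotient is a complex of sums of shifts of $B_\lambda$, with differential in the radical. By \eqref{eq:GammaB}, the object $B_\lambda$ is nonzero in the quotient, where its ring of degree $0$ endomorphisms is local. Tensoring with $\FT$ is an autoequivalence of the homotopy category of the quotient. Hence $\overline D$ is nonzero and indecomposable, and every chain map $\overline D\to\overline D(m)[l]$ with $l\ne0$ is null-homotopic.

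Suppose that the first and last nonzero terms of $\overline D$ lie in degrees $i<j$. For suitable $m$, there is a map $\overline D{}^{\,i}\to\overline D{}^{\,j}(m)$ which is the identity on one copy of $B_\lambda$. It defines a chain map $\overline D\to\overline D(m)[j-i]$. This map is not null-homotopic, because null-homotopic maps lie in the radical. This is a contradiction, so $\overline D$ is a single shifted copy of $B_\lambda$. Extending scalars to $\QQ_p$ and applying (C3), we see that the shift is $\Sigma_\lambda$.
\end{proof}

\section{Eigenmaps}\label{sec:eigenmaps}

\subsection{Deformed Rouquier complexes}
We recall the construction of \cite{GH}, in a form which makes it clear that no denominators appear. Let $y_1,\ldots,y_n$ be variables of internal degree $-2$ and homological degree $2$. In a braid word, label the strands by their left endpoints. Suppose that strands $a$ and $b$ enter the letter $F_i^{\pm1}$ from the left in positions $i$ and $i+1$, and put $u=y_a-y_b$. Replace the differentials of this letter by:
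$$
d+uh\ \text{ on }F_i[y],\qquad h+ud\ \text{ on }F_i^{-1}[y]
$$
Write $x$ and $x'$ for the left and right actions. In both cases, the square of the new differential is:
$$
u(x_i-x'_{i+1})=y_a(x_i-x_{i+1}')+y_b(x_{i+1}-x_i')
$$
These expressions telescope along the strands. Hence the word \eqref{eq:FT} gives a bimodule endomorphism $\delta$ of $\FT[y]$, which reduces to the usual differential at $y=0$ and satisfies:
\begin{equation}\label{eq:curvature}
\delta^2=\sum_{a=1}^ny_a(x_a-x_a')
\end{equation}

There is a closed map $F_i[y]\to F_i^{-1}[y]$ of degree $0$, given by the identity on $B_i$ and by $u$ on $R$. It is an isomorphism once $u$ is inverted.

Next, the complex $F_iF_i^{-1}$ reduces to $R$ over $\ZZ$ by cancelling two invertible components of its differential. A component which raises the homological degree by one cannot involve $y$, so the same two cancellations apply to the deformed complex. They leave $R[y]$, whose differential is zero by parity.

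Composing these two steps, we obtain a closed map $F_iF_i[y]\to R[y]$. We apply it to each $L_m$ repeatedly, starting from the middle of the word. The result is the \textbf{splitting map}:
$$
\psi:\FT[y]\longrightarrow R[y]
$$
It is defined over $\ZZ$, it has degree $0$, and it becomes a homotopy equivalence after inverting all $y_a-y_b$.

The right hand side of \eqref{eq:curvature} acts by zero on $\Hom(R,\FT)[y]$. This is therefore a complex, and we denote its cohomology by $H$. The splitting map induces a $\ZZ[x,y]$-linear map $\psi:H\to\ZZ[x,y]$. We will use the following results.

\begin{itemize}
\item[(H1)] \cite{EH1,HM} The cohomology of $\Hom(R,\FT)$ is a free abelian group, concentrated in even homological degrees.
\item[(H2)] \cite{GH} Over $\QQ$, the deformed complexes satisfy the braid relations up to homotopy equivalence, and $\psi$ maps $H\otimes\QQ$ isomorphically onto the ideal:
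$$
J=\bigcap_{a<b}(x_a-x_b,\ y_a-y_b)\subset\QQ[x,y]
$$
\end{itemize}

Statement (H1) is the part of Hochschild degree zero in the integral computation of the homology of the $(n,n)$ torus link.

\subsection{Lifting the determinants}

\begin{proposition}\label{prop:lift}
There is a homogeneous cocycle $\widehat\alpha_\lambda\in\Hom(R,\FT)[y]$, defined over $\ZZ$, such that $\psi(\widehat\alpha_\lambda)=\Delta_\lambda$.
\end{proposition}

\begin{proof}
The filtration of $\Hom(R,\FT)[y]$ by powers of $(y_1,\ldots,y_n)$ is finite in each homological degree. By (H1), its spectral sequence degenerates. Hence $H$ is a free $\ZZ[y]$-module, and its formation commutes with reduction modulo any prime $p$.

The map $\psi:H/pH\to\FF_p[x,y]$ becomes an isomorphism after inverting the $y_a-y_b$, and its source is free over $\FF_p[y]$. It is therefore injective. Since this holds for all $p$, the cokernel of $\psi:H\to\ZZ[x,y]$ has no $\ZZ$-torsion.

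The determinant $\Delta_\lambda$ lies in $J$. By (H2), a nonzero multiple of $\Delta_\lambda$ lies in $\psi(H)$, and hence so does $\Delta_\lambda$.
\end{proof}

The polynomial $\Delta_\lambda$ has degree $c(\lambda^t)$ in $x$ and degree $c(\lambda)$ in $y$. Setting $y=0$ in $\widehat\alpha_\lambda$ thus gives a chain map:
$$
\alpha_\lambda:\Sigma_\lambda R\longrightarrow\FT
$$

\begin{example}
For $n=2$, we have $\FT\simeq[B_1(-1)\to B_1(1)\to R(2)]$. Up to sign, $\Delta_{(2)}=x_2-x_1$ corresponds to the map $h$ into the first term, and $\Delta_{(1,1)}=y_2-y_1$ corresponds to the inclusion of the last term.
\end{example}

\subsection{Evaluation on a grid}

\begin{proposition}\label{prop:unit}
The maps $\alpha_\lambda\otimes B_\lambda$ and $B_\lambda\otimes\alpha_\lambda$ are homotopy equivalences over $\CS(\ZZ)/\CI_{\rhd\lambda}$.
\end{proposition}

\begin{proof}
The degree $0$ endomorphisms of a bounded complex in the homotopy category of the quotient form a finitely generated abelian group, and this group commutes with flat base change. Applying this to the two cones, we may work over $\ZZ_p$ for an arbitrary prime $p$. We treat $\alpha_\lambda\otimes B_\lambda$, as the other case is symmetric.

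By Proposition \ref{prop:shift}, this map is identified in the quotient with an endomorphism of $\Sigma_\lambda B_\lambda$, hence with a scalar in $\ZZ_p$. We must show that the scalar is a unit. By \eqref{eq:GammaB}, it suffices to show that $\Gamma(\alpha_\lambda\otimes B_\lambda)(\eta)$ is nonzero in cohomology.

Introduce one variable $b_j$ for each block of $\lambda$, and set $y_i=b_j$ for all $i$ in the $j$-th block. The sum of the $x_i$ over a block acts on $B_\lambda$ in the same way from both sides. By \eqref{eq:curvature}, the square of $\delta\otimes1$ on $(\FT\otimes B_\lambda)[b]$ is therefore:
$$
\sum_jb_j\sum_{i\in\text{block }j}(x_i-x_i')
$$
where $x$ and $x'$ now denote the outer actions. This operator is killed by $\Gamma$. Hence:
$$
G=\Gamma(\FT\otimes B_\lambda)[b]
$$
is a complex. The element $z=(\widehat\alpha_\lambda\otimes1)\circ\eta$ is a cocycle in $G$ of homological degree $2c(\lambda)$.

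The chain map $\psi\otimes1:G\to\FF[b]\cdot\eta$ sends $z$ to $\Delta_\lambda(\xi,b)\,\eta$. To evaluate the determinant \eqref{eq:Delta}, replace each monomial $x^ry^s$ by $x^r(y-b_1)\cdots(y-b_s)$. This is a unitriangular column operation, since $\lambda$ is a Young diagram. It makes the matrix block triangular, with multiples of Vandermonde matrices on the diagonal. We obtain:
$$
\Delta_\lambda(\xi,b)=\pm\,V_\lambda(\xi)\prod_{l<j}(b_j-b_l)^{\lambda_j}\ \neq\ 0\quad\text{in }\FF[b]
$$
The target of $\psi\otimes1$ has zero differential, so $z$ is nonzero in $H^{2c(\lambda)}(G)$.

By Proposition \ref{prop:shift}, the cohomology of $G/(b)G=\Gamma(\FT\otimes B_\lambda)$ is concentrated in degree $2c(\lambda)$. So the cohomology of $(b)^mG/(b)^{m+1}G$ is concentrated in degree $2c(\lambda)+2m$. The filtration by powers of $(b)$ is finite in each degree, and it follows that $H^{2c(\lambda)}((b)G)=0$. Therefore:
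$$
H^{2c(\lambda)}(G)\longrightarrow H^{2c(\lambda)}(G/(b)G)
$$
is injective. It sends $z$ to $\Gamma(\alpha_\lambda\otimes B_\lambda)(\eta)$, which is therefore nonzero.
\end{proof}

\subsection{Conjugation}
To pass from $B_\lambda$ to the whole ideal $\CI_\lambda$, we use the fact that $\Delta_\lambda$ is alternating.

\begin{proposition}\label{prop:conj}
Over $\ZZ$, we have $F_i\otimes\Cone(\alpha_\lambda)\simeq\Cone(\alpha_\lambda)\otimes F_i$ for all $i$.
\end{proposition}

\begin{proof}
Choose equivalences $F_iF_i^{-1}\simeq R$ and $F_i\,\FT\,F_i^{-1}\simeq\FT$. Conjugation by $F_i$ then defines a graded automorphism $\theta$ of the cohomology of $\Hom(R,\FT)$. It suffices to show that $\theta(\alpha_\lambda)=\pm\alpha_\lambda$. By (H1), each bidegree of this cohomology is a lattice, so we need only show that $\theta(\alpha_\lambda)$ is a rational multiple of $\alpha_\lambda$.

By (H2), conjugation by the deformed complex $F_i[y]$ defines a graded automorphism $\widehat\theta$ of $H\otimes\QQ\cong J$. At $y=0$ it reduces to a nonzero multiple of $\theta$. This is because the degree $0$ endomorphisms of the invertible objects $R$ and $\FT$ are scalars.

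The crossing exchanges the labels $y_i$ and $y_{i+1}$. Moreover, the left action of $x_j$ on $F_i[y]$ is homotopic to the right action of $x_{s_i(j)}$, as one sees by differentiating the square of the differential with respect to $y_j$. Hence $\widehat\theta$ is semilinear for the diagonal action of $s_i$ on $\QQ[x,y]$.

It follows that $s_i\circ\widehat\theta$ is a $\QQ[x,y]$-linear automorphism of $J$ of degree $0$. An endomorphism of a nonzero ideal in a normal noetherian domain is multiplication by an element of the domain. So $s_i\circ\widehat\theta$ is a scalar. Since $s_i(\Delta_\lambda)=-\Delta_\lambda$, the class of $\widehat\alpha_\lambda$ is an eigenvector of $\widehat\theta$. Setting $y=0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigenmaps}]
Consider the complexes $X\in K^b(\CS(\ZZ))$ such that $\Cone(\alpha_\lambda)\otimes X$ is contractible modulo $\CI_{\rhd\lambda}$. They form a thick subcategory, closed under shifts and under tensoring on the right. It contains $B_\lambda$ by Proposition \ref{prop:unit}.

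By Proposition \ref{prop:conj}, this subcategory is closed under tensoring on the left by $F_i$. Since $B_i$ is the cone of $R(1)[-1]\to F_i$, it is also closed under tensoring on the left by $B_i$. Hence it contains $\CI_\lambda$.

The same argument applies to $X\otimes\Cone(\alpha_\lambda)$. Contracting homotopies survive any extension of scalars, so the statement holds over every commutative ring.
\end{proof}

\section{Categorical idempotents}\label{sec:idempotents}

\subsection{The filtration by ideals}
It is enough to prove Theorem \ref{thm:projectors} and Corollary \ref{cor:tableaux} over $\ZZ$. The idempotents themselves come from a standard resolution argument (compare \cite{Ho}). The new input is Theorem \ref{thm:eigenmaps}.

List the partitions of $n$ as $\lambda^1\prec\cdots\prec\lambda^r$, in a total order which refines dominance. Let $\CJ_i$ be the tensor ideal generated by the $B_{\lambda^j}$ with $j\ge i$. Then $\CJ_1=\CS(\ZZ)$ and $\CJ_{r+1}=0$, and each $\CJ_i$ is closed under taking adjoints.

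Write $\add(G)$ for the summands of finite sums of shifts of an object $G$. Let $G_0$ be the sum of the Bott--Samelson bimodules of all reduced words. Then $\CS(\ZZ)=\add(G_0)$. Indeed, the degree $0$ endomorphisms of a given object which factor through $\add(G_0)$ form a subgroup, and by (C1) this subgroup becomes the whole group over every $\ZZ_p$. It follows that:
$$
\CJ_i=\add(G_i),\qquad G_i=\bigoplus_{j\ge i}G_0\otimes B_{\lambda^j}\otimes G_0
$$

Call a bounded above complex $Y$ \textbf{$i$-pure} if its terms lie in $\CJ_i$ and $\Hom(M,Y)$ is acyclic for all $M\in\CJ_{i+1}$. By adjunction, the tensor product of an $i$-pure complex with a bimodule, on either side, is $i$-pure. The same holds for its tensor product with any bounded above complex, because the resulting double complexes have finite diagonals.

\begin{lemma}\label{lem:pure}
Let $Y$ be $i$-pure. Then tensoring $Y$ on either side with $\Cone(\alpha_{\lambda^i})$, or with a bounded above complex whose terms lie in $\CJ_{i+1}$, gives a contractible complex.
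\end{lemma}

\begin{proof}
In the second case, the product is $i$-pure and has terms in $\CJ_{i+1}$, so Lemma \ref{lem:resolve}(a) applies.

For the first case, put $C=\Cone(\alpha_{\lambda^i})$ and let $M\in\CJ_i$. By Theorem \ref{thm:eigenmaps} and Lemma \ref{lem:retract}, the complex $M^\vee\otimes C$ is a homotopy retract of a bounded complex with terms in $\CJ_{i+1}$. The same is then true of its adjoint $C^\vee\otimes M$. Hence:
$$
\Hom(M,C\otimes Y)\cong\Hom(C^\vee\otimes M,Y)
$$
is acyclic. The terms of $C\otimes Y$ lie in $\CJ_i$, so it is contractible by Lemma \ref{lem:resolve}(a). The argument for $Y\otimes C$ is symmetric.
\end{proof}

\subsection{Proving Theorem \ref{thm:projectors}}
By Lemma \ref{lem:resolve}(b), there are bounded above complexes $U_i$ with terms in $\CJ_i$, together with maps $U_i\to R$ which become quasi-isomorphisms after applying $\Hom(G_i,-)$. We take $U_1=R$ and $U_{r+1}=0$. By Lemma \ref{lem:resolve}(a), the map $U_{i+1}\to R$ lifts to $U_i$ up to homotopy. Define:
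$$
P_{\lambda^i}=\Cone(U_{i+1}\to U_i)
$$
This complex is $i$-pure, and $R$ is an iterated cone of the $P_\lambda$.

Lemma \ref{lem:pure} gives part (b). It also shows that $P_\lambda\otimes Y\otimes P_\mu\simeq0$ for $\lambda\ne\mu$ and any bounded above $Y$. Combining this with the decomposition of $R$, we get:
\begin{equation}\label{eq:central}
P_\lambda\otimes Y\simeq P_\lambda\otimes Y\otimes P_\lambda\simeq Y\otimes P_\lambda
\end{equation}
Taking $Y=R$ in these statements proves part (a).

Finally, let $K$ be the product of all the cones in some order. The factors to the right of $\Cone(\alpha_{\lambda^i})$ preserve $i$-purity, so $K\otimes P_{\lambda^i}\simeq0$ by Lemma \ref{lem:pure}. This holds for all $i$, hence $K\simeq0$. This proves part (c). \qed

\subsection{Standard Young tableaux}

\begin{proof}[Proof of Corollary \ref{cor:tableaux}]
Apply Theorem \ref{thm:projectors} to each subgroup $S_m\subset S_n$. By \eqref{eq:central}, the resulting idempotents commute with each other. So $R$ is an iterated cone of orthogonal idempotents $P_{\mu_1}\otimes\cdots\otimes P_{\mu_n}$, where $\mu_m$ is a partition of $m$, and these have the stated eigenvalues. It remains to show that:
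$$
Y=P_\mu\otimes P_\lambda\simeq0\qquad\text{if }|\mu|=m-1,\ |\lambda|=m\text{ and }\mu\not\subset\lambda
$$
By Lemma \ref{lem:resolve}(a), this is equivalent to the acyclicity of $\Hom(G_0,Y)$. That complex is finitely generated in each bidegree, so we may work over $\ZZ_p$.

Write $w\in S_m$ as $w=uv$, where $u\in S_{m-1}$ and $v$ is minimal in the coset $S_{m-1}w$. Then $\nu(u)\subset\nu(w)$. In characteristic zero, the following two facts are known \cite{Ge1,Ge2}:
\begin{itemize}
\item if $B_w\in\CI_\kappa$ for a partition $\kappa$ of $m$, then $\nu(w)\unrhd\kappa$;
\item if $B_w$ is a summand of $A\otimes M$, where $A$ lies in the ideal $\CI_\kappa$ for $S_{m-1}$, then $\nu(u)\unrhd\kappa$.
\end{itemize}
Both facts hold over $\ZZ_p$ as well, since $B_w\otimes\QQ_p$ contains the indecomposable bimodule of $w$ in characteristic zero as a summand.

So if $B_w$ occurs in $Y$, then $\nu(u)\succeq\mu$ and $\nu(w)\succeq\lambda$. As $\mu\not\subset\lambda$, at least one of these inequalities is strict. We claim that $\Hom(B_w,Y)$ is acyclic in either case.

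If $\nu(w)\succ\lambda$, this follows from (C2) and the purity of $Y$. Suppose that $\nu(u)\succ\mu$. By (C2) and Lemma \ref{lem:pure}, we have $B_u^\vee\otimes P_\mu\simeq0$. The bimodule $B_w$ is a summand of $B_u\otimes M$ for some $M$, and:
$$
\Hom(B_u\otimes M,Y)\cong\Hom(M,B_u^\vee\otimes P_\mu\otimes P_\lambda)
$$
is acyclic. This proves the claim. Lemma \ref{lem:resolve}(a), applied to the sum of the $B_w$ which occur in $Y$, now gives $Y\simeq0$.
\end{proof}

\section{Appendix}\label{sec:appendix}

Here $\CS$ stands for $\CS(\ZZ)$ or $\CS(\ZZ_p)$.

\begin{lemma}\label{lem:retract}
Let $X$ be a bounded complex which is contractible modulo a tensor ideal $\CI$. Then $X$ is a homotopy retract of a bounded complex with terms in $\CI$.
\end{lemma}

\begin{proof}
Assume that $X$ lies in degrees $0,\ldots,N$, with differential $\partial$. By hypothesis, its identity is homotopic to a chain map $f$ whose components factor as:
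$$
X^j\xrightarrow{\ \beta_j\ }I^j\xrightarrow{\ \gamma_j\ }X^j,\qquad I^j\in\CI
$$
The maps $\beta_{j+1}\partial\gamma_j$ make $I$ into a complex. The formulas $\beta_jf^{\,j}$ and $f^{\,N-j}\gamma_j$, where exponents denote powers of $f$, define chain maps $X\to I$ and $I\to X$. Their composite is $f^{N+1}$, which is homotopic to the identity.
\end{proof}

\begin{lemma}\label{lem:resolve}
Let $G$ be an object of $\CS$.
\begin{itemize}
\item[(a)] Let $Y$ be a bounded above complex with terms in $\add(G)$, and let $Z$ be a complex such that $\Hom(G,Z)$ is acyclic. Then every chain map from $Y$ to a shift of $Z$ is null-homotopic. In particular, $Y$ is contractible if $\Hom(G,Y)$ is acyclic.
\item[(b)] There is a bounded above complex $U$ with terms in $\add(G)$, and a chain map $U\to R$ which becomes a quasi-isomorphism after applying $\Hom(G,-)$.
\end{itemize}
\end{lemma}

\begin{proof}
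The graded ring $E=\End(G)$ is finite over $R$, hence noetherian. The functor $\Hom(G,-)$ identifies $\add(G)$ with the category of finitely generated graded projective $E$-modules, and it is bijective on morphisms whose source lies in $\add(G)$. Part (a) is then the usual property of bounded above complexes of projective modules. For part (b), take a projective resolution of $\Hom(G,R)$.
\end{proof}

\end{document}
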